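\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{a4wide,amssymb}

\newcommand{\A}{\mathcal A}
\newcommand{\D}{\mathcal D}
\newcommand{\I}{\mathcal I}
\newcommand{\J}{\mathcal J}
\newcommand{\K}{\mathcal K}
\newcommand{\N}{\mathcal N}
\newcommand{\U}{\mathcal U}
\newcommand{\Q}{\mathcal Q}
\newcommand{\Pow}{\mathcal P}
\newcommand{\IB}{\mathbb B}
\newcommand{\IR}{\mathbb R}
\newcommand{\w}{\omega}
\newcommand{\e}{\varepsilon}
\newcommand{\nonM}{\mathrm{non}(\mathcal M)}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\title{Completely non-measurable unions of null and meager sets}
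\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove in ZFC that every point-finite family of null (or meager) subsets of a Polish space splits into infinitely many subfamilies whose unions are completely non-measurable in the union of the family. In particular, every partition of $[0,1]$ into null sets has a subfamily whose union has inner measure $0$ and outer measure $1$. This confirms a conjecture of Cicho\'n for measure and category. For arbitrary $\sigma$-ideals the conjecture consistently fails.
\end{abstract}
\maketitle

\section{Introduction and selected results}

Our starting point is the Four Poles Theorem of Brzuchowski, Cicho\'n, Grzegorek and Ryll-Nardzewski \cite{BCGRN}.

\begin{theorem}\label{t:4P}
Let $\I$ be a $\sigma$-ideal with a Borel base on a Polish space. If a family $\J\subseteq\I$ is point-finite and $\bigcup\J\notin\I$, then the union of some subfamily of $\J$ lies outside the $\sigma$-algebra generated by $\I$ and the Borel sets.
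\end{theorem}

Here \emph{point-finite} means that no point lies in infinitely many members of $\J$. Sets outside $\I$ are called \emph{$\I$-positive}. A set $C\subseteq D$ is \emph{completely $\I$-non-measurable in $D$} if, for every Borel set $B$ with $B\cap D\notin\I$, both $B\cap C$ and $B\cap D\setminus C$ are $\I$-positive. Cicho\'n conjectured that, for covers of the space, the union in Theorem~\ref{t:4P} can be made completely non-measurable (see \cite{RZ}).

The known results towards this conjecture are of two kinds. Those of the first kind use additional hypotheses. Cicho\'n, Morayne, Ra\l owski, Ryll-Nardzewski and \.Zeberski \cite{CMRRZ} assume equalities between cardinal invariants of $\I$, and \cite{RZ2} treats suitably definable families. For ccc ideals, Ra\l owski and \.Zeberski \cite{RZ}, improving \cite{Z}, obtain complete non-measurability if there is no quasi-measurable cardinal below $\mathfrak c$.

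Those of the second kind hold in ZFC for non-definable families. Partitions into meager sets can be handled by the Gitik--Shelah theorem, see \cite{CMRRZ}. For partitions of $[0,1]$ into null sets, Fremlin and Todor\v cevi\'c \cite{FT} found, for each $\e>0$, a union of inner measure at most $\e$ and outer measure at least $1-\e$. Banakh, Ra\l owski and \.Zeberski \cite[Theorems 1.2 and 1.5]{BRZ} used their Set-Cover game to show that, in the setting of Theorem~\ref{t:4P}, there are $\J'\subseteq\J$ and a Borel set $B$ such that $B\cap\bigcup\J'$ is $\I$-positive and has no $\I$-positive Borel subset. For measure they also obtained finite partitions of $\J$ whose unions have inner measure zero outside a set of measure less than $\e$, and they proved an analogue for category \cite[Theorems 1.7 and 1.8]{BRZ}. As far as we know, the conjecture has remained open even for partitions of $[0,1]$ into null sets.

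We prove the conjecture for measure and for category. In place of the winning families of \cite{BRZ} we use the following notion. A probability space is \emph{separable} if its measure algebra is separable in the metric $\mu(a\triangle b)$.

\begin{definition}\label{d:control}
Let $\I$ be a $\sigma$-ideal on a set $X$. A family $\A$ of subsets of $X$ is \emph{$\I$-controlled} if there are separable probability spaces $(X,\Sigma_k,\mu_k)$, $k\in\w$, such that
\begin{enumerate}
\item $\mu_k^*(I)=0$ for all $I\in\I$ and $k\in\w$;
\item for every $A\in\A$ and every $\I$-positive set $S\subseteq A$ there are $k\in\w$ and $E\in\Sigma_k$ with $E\subseteq A$ and $\mu_k^*(E\cap S)>0$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{t:main1}
Let $\I$ be a $\sigma$-ideal on a set $X$ with $|X|\le\mathfrak c$, and let $\A$ be an $\I$-controlled family. Every point-finite family $\J\subseteq\I$ has a partition $\J=\bigcup_{n\in\w}\J_n$ such that
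$$\textstyle A\cap\bigcup\J_n\setminus\bigcup(\J\setminus\J_n)\notin\I$$
for every $n\in\w$ and every $A\in\A$ with $A\cap\bigcup\J\notin\I$.
\end{theorem}

In Section~\ref{s:control} we check that the Borel sets are controlled for both classical ideals. This gives our principal application.

\begin{theorem}\label{t:classical}
Let $X$ be a nonempty Polish space. Let $\I$ be either the ideal of meager sets or the ideal of null sets of a nonzero $\sigma$-finite Borel measure on $X$. Every point-finite family $\J\subseteq\I$ has a partition $\J=\bigcup_{n\in\w}\J_n$ such that, for every nonempty proper subset $\Omega$ of $\w$, the set $\bigcup_{n\in\Omega}\bigcup\J_n$ is completely $\I$-non-measurable in $\bigcup\J$.
\end{theorem}

\begin{corollary}\label{c:interval}
Every point-finite cover of $[0,1]$ by Lebesgue null sets has a subfamily whose union has inner measure $0$ and outer measure $1$.
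\end{corollary}

So for these ideals one can take $B=X$ in \cite[Theorem 1.5]{BRZ}. In \cite[Theorems 1.7 and 1.8]{BRZ} no exceptional set is needed and two pieces suffice, and in \cite{FT} one can take $\e=0$.

Theorem~\ref{t:main1} is deduced in Section~\ref{s:impl} from Theorem~\ref{t:main}, which concerns arbitrary separable probability spaces. The same theorem yields the transversal theorem of Kumar and Shelah \cite{KS} in a few lines. Section~\ref{s:limits} shows that the restrictions in our results are needed: the set $B$ of \cite{BRZ} cannot be removed in ZFC for all $\sigma$-ideals, and, given the consistency of a measurable cardinal, Theorem~\ref{t:classical} extends neither to all ccc ideals nor to $\w_1$ pieces.

Like \cite{CMRRZ,GS2,KS}, we rely on the Gitik--Shelah theorem \cite{GS1}. Lemma~\ref{l:split} is an approximate splitting in the spirit of \cite{FT}. Comparing a cardinal invariant of the reals with the completeness of an ideal, as in Claim~\ref{cl:non}, is a device going back to \cite{GS1}. Claim~\ref{cl:dense} is related to Shelah's characterization of Cohen forcing among Suslin ccc forcings by preservation of non-meagerness \cite{Sh630}.

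\section{Preliminaries}

Ideals are proper. An ideal is \emph{$\kappa$-complete} if it is closed under unions of fewer than $\kappa$ sets, and \emph{$\w_1$-saturated} if every disjoint family of positive sets is countable. An ideal on a cardinal $\kappa$ is \emph{normal} if it contains $\{\alpha:\exists\beta<\alpha\ (\alpha\in Z_\beta)\}$ whenever it contains all the sets $Z_\beta$, $\beta<\kappa$.

A set $T$ is \emph{Ulam-small} if every countably complete ultrafilter on $T$ is principal. All sets of cardinality at most $\mathfrak c$ are Ulam-small. If a $\sigma$-ideal $\N$ on an Ulam-small set $T$ contains all singletons, then $\Pow(T)/\N$ is atomless.

A \emph{measure algebra} is a complete Boolean algebra $\IB$ with a strictly positive $\sigma$-additive probability measure $\mu$. Let $\IB$ be the measure algebra of a probability space $(X,\Sigma,\mu)$. The \emph{hull} $[S]\in\IB$ of a set $S\subseteq X$ is the class of a measurable superset of $S$ of least measure. Then $\mu([S])=\mu^*(S)$ and $[\bigcup_nS_n]=\bigvee_n[S_n]$. The \emph{kernel} $\langle S\rangle=1\setminus[X\setminus S]$ is the class of a measurable subset of $S$ of greatest measure, so $\mu(\langle S\rangle)=\mu_*(S)$. A set is \emph{null} if its outer measure is zero.

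Two constructions preserve separability. A set $S$ with $\mu^*(S)>0$ is a \emph{subspace}, with the trace $\sigma$-algebra and the outer measure $\mu^*/\mu^*(S)$. The \emph{sum} of spaces $(X_k,\Sigma_k,\mu_k)$, $k\in\w$, is their disjoint union, with the outer measure $S\mapsto\sum_k2^{-k-1}\mu_k^*(S\cap X_k)$.

We use two results from the literature. The first is due to Gitik and Shelah \cite{GS1}; see also \cite[Chapter 54]{F}.

\begin{theorem}\label{t:GS}
Let $\N$ be a $\sigma$-ideal on a set $T$ such that $\Pow(T)/\N$ is atomless. Then $\Pow(T)/\N$ has no countable dense subset and is not isomorphic to a separable measure algebra.
\end{theorem}

Let $\nonM$ be the least cardinality of a non-meager subset of $\w^\w$. A nonempty Polish space is an open continuous image of $\w^\w$, so it has a non-meager subset of cardinality at most $\nonM$. Call $G\subseteq\w^\w$ \emph{matching} if every $h\in\w^\w$ agrees infinitely often with some $g\in G$. The second result is due to Bartoszy\'nski and Miller, see \cite[\S2.4]{BJ}.

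\begin{theorem}\label{t:BM}
The least cardinality of a matching family is $\nonM$.
\end{theorem}

We also need two known lemmas, the second of which is Solovay's \cite{So}.

\begin{lemma}\label{l:caliber}
If $b_\eta$, $\eta<\w_1$, are nonzero elements of a separable measure algebra, then $\bigwedge_{\eta\in\Omega}b_\eta\ne0$ for some countably infinite set $\Omega\subseteq\w_1$.
\end{lemma}

\begin{proof}
By separability, there is $\zeta$ such that every neighborhood of $b_\zeta$ contains $b_\eta$ for infinitely many $\eta$. Choose distinct $\eta_n$ with $\mu(b_{\eta_n}\triangle b_\zeta)<2^{-n-2}\mu(b_\zeta)$. Then $\mu(\bigwedge_nb_{\eta_n})\ge\frac12\mu(b_\zeta)$.
\end{proof}

\begin{lemma}\label{l:normal}
Let $\K$ be an $\w_1$-saturated $\sigma$-ideal on $T$ containing all singletons. There are an uncountable cardinal $\kappa\le|T|$, a set $R\subseteq T$ and a function $g:R\to\kappa$ such that $\N=\{A\subseteq\kappa:g^{-1}[A]\in\K\}$ is a normal $\kappa$-complete ideal containing all singletons.
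\end{lemma}

\begin{proof}
Let $\kappa$ be the least cardinality of a subfamily of $\K$ with positive union. Then $\K$ is $\kappa$-complete. Call a function from a positive set to $\kappa$ \emph{spread} if its fibers belong to $\K$. Such functions exist by the choice of $\kappa$.

There is a spread $g$ such that no spread $h$ with $\operatorname{dom}h\subseteq\operatorname{dom}g$ satisfies $h<g$ on $\operatorname{dom}h$. Indeed, suppose not. Given a spread $g_n$, we can apply this supposition to its restrictions and glue countably many functions with disjoint domains. This gives a spread $g_{n+1}<g_n$ with $\operatorname{dom}g_n\setminus\operatorname{dom}g_{n+1}\in\K$. A point of $\bigcap_n\operatorname{dom}g_n$ then yields an infinite decreasing sequence of ordinals.

For such $g$ only normality needs checking. Let $Z_\beta\in\N$ for $\beta<\kappa$. On the set $Z=\{\alpha:\exists\beta<\alpha\ (\alpha\in Z_\beta)\}$ choose $\rho(\alpha)<\alpha$ with $\alpha\in Z_{\rho(\alpha)}$. If $Z\notin\N$, then $\rho\circ g$ is a spread function on $g^{-1}[Z]$ lying below $g$, which is impossible.
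\end{proof}

\section{$\I$-controlled families}\label{s:control}

\begin{proposition}\label{p:measure}
Let $\I$ be the null ideal of a nonzero $\sigma$-finite Borel measure on a Polish space. The family of measurable sets is $\I$-controlled.
\end{proposition}

\begin{proof}
Let every $\mu_k$ be the completion of one Borel probability measure with the same null sets. It is separable because the Borel $\sigma$-algebra is countably generated. In Definition~\ref{d:control}(2) take $E=A$.
\end{proof}

\begin{proposition}\label{p:category}
Let $\I$ be a $\sigma$-ideal on $X$ and $\U$ a countable family of subsets of $X$. The family of all sets $A$ such that $A\triangle\bigcup\mathcal V\in\I$ for some $\mathcal V\subseteq\U$ is $\I$-controlled. In particular, if $\I$ is the meager ideal of a nonempty Polish space, then the family of sets with the Baire property is $\I$-controlled.
\end{proposition}

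\begin{proof}
For each $\I$-positive $U\in\U\cup\{X\}$ define a two-valued measure $\mu_U$ by putting $\mu_U(E)=0$ if $U\cap E\in\I$, and $\mu_U(E)=1$ if $U\setminus E\in\I$. These countably many measures are separable and vanish on $\I$. Let $A\triangle\bigcup\mathcal V\in\I$, and let $S\subseteq A$ be positive. Then $S\cap U\notin\I$ for some $U\in\mathcal V$. Hence $\mu_U(A)=1$ and $\mu_U^*(S)=1$, and we can take $E=A$. For the last assertion let $\U$ be a countable base.
\end{proof}

\section{Hull operators and thin sets}\label{s:thin}

\begin{definition}
A \emph{hull operator} on a set $T$ is a map $e$ from $\Pow(T)$ to a separable measure algebra $(\IB,\mu)$ such that $e(\emptyset)=0$ and $e(\bigcup_{n\in\w}A_n)=\bigvee_{n\in\w}e(A_n)$ for all sets $A_n\subseteq T$. It is \emph{diffuse} if it vanishes on singletons. A set $A\subseteq T$ is \emph{$e$-thin} if $e(T\setminus A)=e(T)$.
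\end{definition}

The basic example is $e(A)=[f^{-1}[A]]$, where $f$ is any function from a subset of a separable probability space to $T$. Given a hull operator $e$, we write $\nu(A)=\mu(e(A))$. The function $\nu$ is continuous along increasing sequences. The goal of this section is the following theorem.

\begin{theorem}\label{t:thin}
Let $T$ be Ulam-small and let $\K$ be a $\sigma$-ideal on $T$ containing all singletons. For any hull operators $e_n$, $n\in\w$, on $T$, some $\K$-positive set is $e_n$-thin for all $n$.
\end{theorem}

\begin{lemma}\label{l:split}
Let $e$ be a diffuse hull operator on an Ulam-small set $T$. Let $A\subseteq T$ and $0\le r<\nu(A)$. Then $A$ has a partition into sets $A_n$, $n\in\w$, with $\nu(A_n)>r$.
\end{lemma}

\begin{proof}
It suffices to split $A$ into two such sets, since we can then iterate and add the leftover to $A_0$. For a finite partition $\Q$ of $A$ and $k\ge1$ put
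$$u_k(\Q)=\bigvee\{e(Q_1)\wedge\dots\wedge e(Q_k):Q_1,\dots,Q_k\in\Q\text{ are distinct}\},\qquad u_k=\bigvee_\Q u_k(\Q).$$
The element $u_k(\Q)$ increases when $\Q$ is refined. Also $e(A)=u_1\ge u_2\ge\cdots$.

Suppose that $u_k\ne u_{k+1}$. Then $b=e(Q_1)\wedge\dots\wedge e(Q_k)\setminus u_{k+1}$ is nonzero for some distinct members $Q_1,\dots,Q_k$ of some $\Q$. For $C\subseteq Q_1$ put $h(C)=b\wedge e(C)$. Refining $\Q$ by $C$ shows that $h(C)\wedge h(Q_1\setminus C)\le u_{k+1}$, so this meet is zero. Thus $h$ is a $\sigma$-homomorphism from $\Pow(Q_1)$ to the algebra of elements below $b$, and it vanishes on singletons. The quotient of $\Pow(Q_1)$ by its kernel is an atomless separable measure algebra, contrary to Theorem~\ref{t:GS}.

Hence $u_k=e(A)$ for all $k$, and we can choose $k$ and $\Q$ with $2(1-2^{-k})\mu(u_k(\Q))>\nu(A)+r$. Form a random set $C$ by including each member of $\Q$ independently with probability $\frac12$. Both $\nu(C)$ and $\nu(A\setminus C)$ have expectation at least $(1-2^{-k})\mu(u_k(\Q))$. So $\nu(C)+\nu(A\setminus C)>\nu(A)+r$ for some $C$. Neither summand exceeds $\nu(A)$, so both exceed $r$.
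\end{proof}

\begin{lemma}\label{l:core}
Let $e$ be a diffuse hull operator on an Ulam-small set $T$, with $e(T)\ne0$. Then there is an $e$-thin set $A$ with $e(A)\ne0$.
\end{lemma}

\begin{proof}
Suppose that all $e$-thin sets belong to the $\sigma$-ideal $\N=\{A:e(A)=0\}$.

Let $\kappa$ be the least cardinality of a subfamily of $\N$ with positive union. Then $\w<\kappa\le|T|$. Choose disjoint sets $R_\alpha\in\N$, $\alpha<\kappa$, with positive union. The formula $e'(A)=e(\bigcup_{\alpha\in A}R_\alpha)$ defines a nonzero diffuse hull operator on $\kappa$ whose null ideal is $\kappa$-complete. If $A$ is $e'$-thin, then $\bigcup_{\alpha\in A}R_\alpha$ is $e$-thin, so $e'(A)=0$. Replacing $e$ by $e'$, and restricting and normalizing the measure algebra, we may therefore assume that
$$T=\kappa,\qquad \N\text{ is $\kappa$-complete},\qquad e(\kappa)=1.$$
In the rest of this proof, ``almost all'' refers to $\N$.

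Put $i(A)=1\setminus e(\kappa\setminus A)$. The map $i$ is monotone and preserves countable intersections. By our supposition, $i(A)=0$ if and only if $A\in\N$. If $i(A)\le i(B)$, then $i(A\setminus B)\le i(B)\wedge i(\kappa\setminus B)=i(\emptyset)=0$. Thus
\begin{equation}\label{eq:order}
i(A)\le i(B)\quad\text{implies}\quad A\setminus B\in\N.
\end{equation}
A set $A$ with $\nu(A)=1$ has thin complement and so contains almost all points. Applying this to the unions of tails of a sequence, we obtain the following.
\begin{equation}\label{eq:limsup}
\text{If $\textstyle\limsup_n\nu(A_n)=1$, then almost every $\alpha$ lies in infinitely many $A_n$.}
\end{equation}

Choose a countable algebra $\D\subseteq\Pow(\kappa)$ such that $i[\D]$ is dense in the separable metric space $i[\Pow(\kappa)]$. Give $\D$ the discrete topology and consider the closed subspace
$$Z=\{z\in\D^\w:\mu(i(z_n)\triangle i(z_{n+1}))\le2^{-n}\text{ for all }n\}$$
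of $\D^\w$. For $z\in Z$ put $K_z=\bigcap_nz_n$. The distance from $i(K_z)$ to $\bigwedge_{n\le m}i(z_n)$ is at most $2^{1-m}$. Hence the map $z\mapsto i(K_z)$ is continuous.

\begin{claim}\label{cl:Fsigma}
Modulo $\N$, every $A\subseteq\kappa$ is a countable union of sets $K_z$, $z\in Z$.
\end{claim}

\begin{proof}
Choose $d_n\in\D$ with $\mu(i(d_n)\triangle i(A))\le2^{-n-1}$. Each tail $z^m=(d_{m+n})_{n\in\w}$ belongs to $Z$. The element $i(K_{z^m})=\bigwedge_{n\ge m}i(d_n)$ lies below $i(A)$, at distance at most $2^{-m}$ from it. Therefore $i(A)\le i(\bigcup_mK_{z^m})$. By \eqref{eq:order}, the sets $K_{z^m}\setminus A$ and $A\setminus\bigcup_mK_{z^m}$ belong to $\N$.
\end{proof}

Let $s_k$, $k\in\w$, list all functions $\kappa\to\w$ with finite range and with fibers in $\D$.

\begin{claim}\label{cl:approx}
For every $\tau:\kappa\to\w$ we have $\sup_k\nu(\{\alpha:s_k(\alpha)=\tau(\alpha)\})=1$.
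\end{claim}

\begin{proof}
Apply Claim~\ref{cl:Fsigma} to the fibers of $\tau$. We get $N\in\N$, points $z^j\in Z$ and numbers $m_j$, $j\in\w$, such that the sets $K_{z^j}$ cover $\kappa\setminus N$ and $\tau=m_j$ on $K_{z^j}\setminus N$. Let $\sigma_n(\alpha)=m_j$ for the least $j\le n$ with $\alpha\in z^j_0\cap\dots\cap z^j_n$, and let $\sigma_n(\alpha)=0$ if there is no such $j$. Each $\sigma_n$ is one of the functions $s_k$. For $\alpha\notin N$ we have $\sigma_n(\alpha)=\tau(\alpha)$ for all large $n$. So the sets $\{\alpha:\forall n\ge m\ (\sigma_n(\alpha)=\tau(\alpha))\}$ increase with $m$ and cover $\kappa\setminus N$. Their $\nu$-values therefore tend to $1$.
\end{proof}

\begin{claim}\label{cl:non}
$\nonM<\kappa$.
\end{claim}

\begin{proof}
By Lemma~\ref{l:split}, there are functions $\rho_n:\kappa\to\w$ with $\nu(\rho_n^{-1}(m))>1-2^{-n}$ for all $n,m\in\w$. Given $h\in\w^\w$, property \eqref{eq:limsup} yields $\alpha$ such that $\rho_n(\alpha)=h(n)$ for infinitely many $n$. So the family $\{(\rho_n(\alpha))_{n\in\w}:\alpha<\kappa\}$ is matching, and $\nonM\le\kappa$ by Theorem~\ref{t:BM}.

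Suppose that $\nonM=\kappa$, and fix a matching family $\{g_\xi:\xi<\kappa\}$. For each $\alpha<\kappa$, the sequences $(s_{g_\xi(n)}(\alpha))_{n\in\w}$ with $\xi<\alpha$ are too few to be matching. Choose a sequence $(\tau_n(\alpha))_{n\in\w}$ that agrees with each of them only finitely often. This defines functions $\tau_n:\kappa\to\w$.

By Claim~\ref{cl:approx}, there is $h\in\w^\w$ with $\nu(\{\alpha:s_{h(n)}(\alpha)=\tau_n(\alpha)\})>1-2^{-n}$ for all $n$. Take $\xi$ such that $g_\xi$ agrees with $h$ infinitely often. By \eqref{eq:limsup}, almost every $\alpha$ satisfies $s_{g_\xi(n)}(\alpha)=\tau_n(\alpha)$ for infinitely many $n$. But this fails for all $\alpha>\xi$, and $\{\alpha:\alpha\le\xi\}\in\N$. This is a contradiction.
\end{proof}

The set $Z^+=\{z\in Z:K_z\notin\N\}=\{z\in Z:i(K_z)\ne0\}$ is open in $Z$, and hence Polish.

\begin{claim}\label{cl:dense}
Every nonempty closed subset $P$ of $Z^+$ has a nonempty relatively open subset $O$ with $\bigcap_{z\in O}K_z\notin\N$.
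\end{claim}

\begin{proof}
The sequences that are dense in $P$ form a comeager subset of the Polish space $P^\w$. By Claim~\ref{cl:non}, there is a non-meager set $W\subseteq P^\w$ of such sequences with $|W|<\kappa$.

Fix $y\in P$. For $w\in W$, continuity shows that $i(K_y)$ lies in the closure of $\{i(K_{w_n}):n\in\w\}$. Hence $i(K_y)\le\bigvee_ni(K_{w_n})\le i(\bigcup_nK_{w_n})$, and $K_y\setminus\bigcup_nK_{w_n}\in\N$ by \eqref{eq:order}. Since $\N$ is $\kappa$-complete, almost every $\alpha\in K_y$ belongs to $\bigcup_nK_{w_n}$ for all $w\in W$ simultaneously.

For such $\alpha$ consider the closed set $P^\alpha=\{z\in P:\alpha\in K_z\}$. We have $W\subseteq\bigcup_n\{w\in P^\w:w_n\in P^\alpha\}$. As $W$ is non-meager, $P^\alpha$ has nonempty interior in $P$. It follows that the sets $\bigcap_{z\in O}K_z$, where $O$ runs over the nonempty members of a countable base of $P$, cover almost all of $K_y$. Since $K_y\notin\N$, one of them is positive.
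\end{proof}

Now put $P_0=Z^+$. As long as $P_\eta\ne\emptyset$, choose $O_\eta\subseteq P_\eta$ by Claim~\ref{cl:dense} and put $P_{\eta+1}=P_\eta\setminus O_\eta$. At limit stages take intersections. Since $Z^+$ is second countable, this strictly decreasing sequence of closed sets reaches $\emptyset$ at a countable stage. So each $K_z$ with $z\in Z^+$ contains one of the countably many positive sets $\bigcap_{y\in O_\eta}K_y$. By Claim~\ref{cl:Fsigma}, these sets are dense in the atomless algebra $\Pow(\kappa)/\N$. This contradicts Theorem~\ref{t:GS}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:thin}]
The map $e=(e_n)_{n\in\w}$ is a hull operator with values in the product of the measure algebras, the $n$th factor having weight $2^{-n-1}$. It suffices to find an $e$-thin set outside $\K$.

Choose $N\in\K$ with $\nu(N)$ maximal. Then $e(C)\le e(N)$ for all $C\in\K$. So the hull operator $e'(C)=e(C)\setminus e(N)$ vanishes on $\K$, and in particular it is diffuse. If $e'(T)=0$, then $T\setminus N$ is as required. Otherwise Lemma~\ref{l:core} gives an $e'$-thin set $A'$ with $e'(A')\ne0$. Put $A=A'\setminus N$. Then $e'(A)=e'(A')\ne0$, so $A\notin\K$. Moreover,
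$$e(T\setminus A)=e(N)\vee e'(T\setminus A')=e(N)\vee e'(T)=e(T).\qedhere$$
\end{proof}

\section{Main technical result}\label{s:main}

For an indexed family $(J_t)_{t\in T}$ of subsets of $X$, a set $A\subseteq T$ and a point $x\in X$, write
$$\textstyle J[A]=\bigcup_{t\in A}J_t\qquad\text{and}\qquad T_x=\{t\in T:x\in J_t\}.$$
The indexed family is \emph{point-finite} if all the sets $T_x$ are finite.

\begin{theorem}\label{t:main}
Let $(X,\Sigma,\mu)$ be a separable probability space and $(J_t)_{t\in T}$ a point-finite family of null sets, where $T$ is Ulam-small. There is a partition $T=\bigcup_{n\in\w}T^n$ such that
$$\mu^*\big(J[T]\setminus J[T\setminus T^n]\big)=\mu^*(J[T])\quad\text{for every }n\in\w.$$
\end{theorem}

We prove the theorem in three lemmas.

\begin{lemma}\label{l:cover}
Under the hypotheses of Theorem~\ref{t:main}, $T$ is a countable union of sets $A$ with $\mu_*(J[A])=0$.
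\end{lemma}

\begin{proof}
Suppose not. Then the countable unions of such sets form a $\sigma$-ideal $\K$ on $T$, and $\K$ contains all singletons.

\begin{claim}\label{cl:hit}
For any $\K$-positive sets $C_\eta$, $\eta<\w_1$, there is a countably infinite set $\Omega\subseteq\w_1$ with the following property: for every $N\in\K$ there is $x\in X$ such that $T_x\setminus N$ meets $C_\eta$ for all $\eta\in\Omega$.
\end{claim}

\begin{proof}
Choose $N_\eta\in\K$ minimizing $\mu_*(J[C_\eta\setminus N_\eta])$. The minimum is attained because $\K$ is closed under countable unions. The kernel $b_\eta=\langle J[C_\eta\setminus N_\eta]\rangle$ is nonzero, since $C_\eta\setminus N_\eta\notin\K$. By minimality, $b_\eta\le\langle J[C_\eta\setminus N]\rangle$ for every $N\in\K$. Take $\Omega$ from Lemma~\ref{l:caliber}. For every $N\in\K$ the set $\bigcap_{\eta\in\Omega}J[C_\eta\setminus N]$ has positive inner measure, and any of its points is as required.
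\end{proof}

A finite set cannot meet infinitely many disjoint sets, so $\K$ is $\w_1$-saturated. Take $\kappa$, $g:R\to\kappa$ and the normal ideal $\N$ from Lemma~\ref{l:normal}. Put
$$F_x=g[T_x\cap R]\qquad\text{and}\qquad X_k=\{x\in X:|F_x|=k\}.$$
Observe that $x\in J[g^{-1}[A]]$ if and only if $F_x\cap A\ne\emptyset$.

\begin{claim}\label{cl:family}
There are $\N$-positive sets $A_\eta\subseteq\kappa$, $\eta<\w_1$, such that $\bigcap_{\eta\in\Omega}A_\eta\in\N$ for every infinite $\Omega\subseteq\w_1$.
\end{claim}

\begin{proof}
For $x\in X_k$ let $f_{k,1}(x),\dots,f_{k,k}(x)$ enumerate $F_x$. For $0\le j\le k$ and $B_1,\dots,B_j\subseteq\kappa$ put
$$X_k(B_1,\dots,B_j)=\{x\in X_k:f_{k,l}(x)\notin B_l\text{ for }l=1,\dots,j\}.$$
For $1\le j\le k$, the map
$$C\mapsto\big[\{x\in X_k(B_1,\dots,B_{j-1}):f_{k,j}(x)\in C\}\big]$$
is a hull operator on $\kappa$. A set $B_j$ is thin for it exactly when $[X_k(B_1,\dots,B_j)]=[X_k(B_1,\dots,B_{j-1})]$.

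Using Theorem~\ref{t:thin}, recursively choose $A_\eta\notin\N$ that is thin for all such operators with $B_1,\dots,B_{j-1}\in\{A_\zeta:\zeta<\eta\}$. At each stage there are only countably many of them. By induction on the number of arguments,
$$[X_k(A_{\eta_1},\dots,A_{\eta_k})]=[X_k]\quad\text{whenever }\eta_1<\dots<\eta_k.$$

Let $\Omega$ be infinite and put $K=\bigcap_{\eta\in\Omega}A_\eta$. For every $k\ge0$, and for $\eta_1<\dots<\eta_k$ in $\Omega$, the set $X_k(A_{\eta_1},\dots,A_{\eta_k})$ is disjoint from $J[g^{-1}[K]]$. So the complement of $J[g^{-1}[K]]$ has hull $\bigvee_k[X_k]=1$. Hence $g^{-1}[K]\in\K$, that is, $K\in\N$.
\end{proof}

Let $\Omega$ be given by Claim~\ref{cl:hit} for the sets $C_\eta=g^{-1}[A_\eta]$. For a finite set $F\subseteq\kappa$ put $\Omega(F)=\{\eta\in\Omega:F\cap A_\eta=\emptyset\}$. If $\Omega(F)$ is infinite, let
$$Z_F=\{\alpha<\kappa:\Omega(F\cup\{\alpha\})\text{ is finite}\},$$
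and otherwise let $Z_F=\emptyset$. In the first case $Z_F$ is the union of the countably many sets $\bigcap_{\eta\in\Omega(F)\setminus\Phi}A_\eta$ with $\Phi\subseteq\Omega$ finite. So $Z_F\in\N$ by Claim~\ref{cl:family}.

For each $\beta<\kappa$, the union of the sets $Z_F$ with $F\subseteq\beta+1$ belongs to $\N$, by $\kappa$-completeness. By normality,
$$Z=\{\alpha<\kappa:\alpha\in Z_F\text{ for some finite }F\subseteq\alpha\}\in\N.$$
The set $\Omega(\emptyset)=\Omega$ is infinite. Adding points one at a time in increasing order, we see that $\Omega(F)$ is infinite for every finite $F\subseteq\kappa\setminus Z$. But the choice of $\Omega$, applied to $N=g^{-1}[Z]$, gives a point $x$ with $\Omega(F_x\setminus Z)=\emptyset$. This is a contradiction.
\end{proof}

Theorem~\ref{t:main} is trivial if $J[T]$ is null. Otherwise we pass to the subspace $J[T]$. So for the rest of this section we assume that $X=J[T]$. For $A\subseteq T$ put
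$$X(A)=X\setminus J[T\setminus A]=\{x\in X:T_x\subseteq A\},$$
and call $A$ \emph{rich} if $\mu^*(X(A))=1$. The set $T$ is rich, and we have to partition it into infinitely many rich sets.

\begin{lemma}\label{l:large}
Let $R\subseteq T$ be rich, let $e$ be a hull operator on $T$, and let $r<\nu(T)$. Then there is $A\subseteq T$ such that $R\setminus A$ is rich and $\nu(A)>r$.
\end{lemma}

\begin{proof}
Let $s=\sup\{\nu(A):R\setminus A\text{ is rich}\}$. Choose sets $A_k$ such that $R\setminus A_k$ is rich and $\nu(A_k)\to s$. Apply Lemma~\ref{l:cover} to the sum of the subspaces $Y_k=X(R\setminus A_k)$ and to the point-finite family of null sets $\bigsqcup_k(J_t\cap Y_k)$, $t\in T$. We obtain a cover $T=\bigcup_{m\in\w}C_m$ with $\mu^*(Y_k\setminus J[C_m])=1$ for all $k$ and $m$.

Since $Y_k\setminus J[C_m]=X(R\setminus(A_k\cup C_m))$, the definition of $s$ gives $\nu(A_k\cup C_m)\le s$. So $e(C_m)\setminus e(A_k)$ has measure at most $s-\nu(A_k)$. Consequently,
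$$\nu(C_0\cup\dots\cup C_m)\le\nu(A_k)+(m+1)(s-\nu(A_k)).$$
Letting first $k\to\infty$ and then $m\to\infty$, we get $\nu(T)\le s$.
\end{proof}

\begin{lemma}\label{l:step}
Let $R\subseteq T$ be rich and let $\e>0$. Then there is $A\subseteq R$ such that $R\setminus A$ is rich and $\mu^*(X(A))>1-\e$.
\end{lemma}

\begin{proof}
Choose $k\ge1$ such that the set $S_0=\{x\in X(R):|T_x|\le k\}$ has outer measure greater than $1-\e$. Choose functions $f_1,\dots,f_k:S_0\to T$ with $T_x=\{f_1(x),\dots,f_k(x)\}$ for all $x\in S_0$.

For $j=1,\dots,k$ we define a set $A_j\subseteq T$ such that $R\setminus(A_1\cup\dots\cup A_j)$ is rich and the set $S_j=\{x\in S_{j-1}:f_j(x)\in A_j\}$ has outer measure greater than $1-\e$. To obtain $A_j$, apply Lemma~\ref{l:large} to the rich set $R\setminus(A_1\cup\dots\cup A_{j-1})$, the hull operator $C\mapsto[\{x\in S_{j-1}:f_j(x)\in C\}]$ and $r=1-\e$.

The set $A=R\cap(A_1\cup\dots\cup A_k)$ is as required, because $S_k\subseteq X(A)$.
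\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Put $R_0=T$. By Lemma~\ref{l:step}, we can recursively choose $A_k\subseteq R_k$ such that $R_{k+1}=R_k\setminus A_k$ is rich and $\mu^*(X(A_k))>1-2^{-k}$. The sets $A_k$ are disjoint, and the union of any infinitely many of them is rich. Partition $\w$ into infinite sets $\Omega_n$, put $T^n=\bigcup_{k\in\Omega_n}A_k$, and add the remaining points of $T$ to $T^0$.
\end{proof}

\section{Some implications of Theorem~\ref{t:main}}\label{s:impl}

\begin{corollary}\label{c:many}
Let $(X,\Sigma_k,\mu_k)$, $k\in\w$, be separable probability spaces. Let $\J$ be an Ulam-small point-finite family of sets that are null for every $\mu_k$. There is a partition $\J=\bigcup_{n\in\w}\J_n$ such that the sets $Y_n=\bigcup\J_n\setminus\bigcup(\J\setminus\J_n)$ satisfy
$$\textstyle\mu_k^*(E\cap Y_n)=\mu_k^*(E\cap\bigcup\J)\quad\text{for all }k,n\in\w\text{ and }E\in\Sigma_k.$$
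\end{corollary}

\begin{proof}
Apply Theorem~\ref{t:main} to the sum $X\times\w$ of the given spaces and the sets $J\times\w$, $J\in\J$. It gives $\mu_k^*(Y_n)=\mu_k^*(\bigcup\J)$ for all $k$ and $n$. Since $Y_n\subseteq\bigcup\J$, these two sets have the same hull with respect to each $\mu_k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main1}]
Point-finiteness gives $|\J|\le\mathfrak c$. So Corollary~\ref{c:many} applies to the measures of Definition~\ref{d:control}. Let $A\in\A$ and $A\cap\bigcup\J\notin\I$. There are $k$ and $E\in\Sigma_k$ with $E\subseteq A$ and $\mu_k^*(E\cap\bigcup\J)>0$. Then $\mu_k^*(A\cap Y_n)>0$, and hence $A\cap Y_n\notin\I$, for every $n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:classical} and Corollary~\ref{c:interval}]
By Propositions~\ref{p:measure} and \ref{p:category}, Theorem~\ref{t:main1} applies to the family of Borel sets. Let $Y_n=\bigcup\J_n\setminus\bigcup(\J\setminus\J_n)$. The set $\bigcup_{n\in\Omega}\bigcup\J_n$ contains $Y_n$ for $n\in\Omega$ and is disjoint from $Y_m$ for $m\notin\Omega$. So it is completely $\I$-non-measurable in $\bigcup\J$. For a cover of $[0,1]$ by null sets, this means that both the set and its complement have outer measure $1$.
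\end{proof}

By Corollary~\ref{c:many}, if the members of $\J$ are both null and meager, then one partition serves both ideals. If only outer measure is of interest, point-finiteness can be dropped. Let $\lambda$ denote Lebesgue measure.

\begin{corollary}
Every family $\J$ of null subsets of $[0,1]$ has a partition $\J=\bigcup_{n\in\w}\J_n$ with $\lambda^*(\bigcup\J_n)=\lambda^*(\bigcup\J)$ for all $n$.
\end{corollary}

\begin{proof}
For each $x\in\bigcup\J$ choose $f(x)\in\J$ containing $x$. Apply Theorem~\ref{t:main} to the fibers of $f$, indexed by the range of $f$, and add the other members of $\J$ to $\J_0$.
\end{proof}

The next corollary is the main theorem of \cite{KS}.

\begin{corollary}[Kumar, Shelah]
Every partition $T$ of a set $X\subseteq[0,1]$ into nonempty countable sets has a transversal of outer measure $\lambda^*(X)$.
\end{corollary}

\begin{proof}
Write each $t\in T$ as $\{x_{t,k}:k\in\w\}$. Apply Theorem~\ref{t:main} to the sum $[0,1]\times\w$ and the disjoint null sets $J_t=\{(x_{t,k},k):k\in\w\}$. For every $n$, the set $\{x_{t,n}:t\in T^n\}$ has the same hull as $\{x_{t,n}:t\in T\}$. So the transversal $\bigcup_n\{x_{t,n}:t\in T^n\}$ has the same hull as $X$.
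\end{proof}

\section{Limitations and open problems}\label{s:limits}

Under the Continuum Hypothesis, Cicho\'n's conjecture holds for all $\sigma$-ideals that have a Borel base and contain the singletons \cite{CMRRZ,RZ2}. The following example shows that in this generality it is independent of ZFC. It also shows that the Borel set $B$ in \cite[Theorem 1.5]{BRZ} cannot always be the whole space.

\begin{example}
Assume $2^{\w_1}=\mathfrak c$. Fix a partition $(P_\beta)_{\beta<\w_1}$ of $2^\w$ into nonempty Borel sets \cite{H}. Let $\I$ be the $\sigma$-ideal on $X=2^\w\times2^\w$ generated by the sets $2^\w\times P_\beta$. Let $(S_x)_{x\in2^\w}$ list all uncountable subsets of $\w_1$, and define $f:X\to\w_1$ by
$$f(x,y)=\min\{\alpha\in S_x:\alpha\ge\beta\}\quad\text{for }y\in P_\beta.$$
The fibers of $f$ partition $X$. They belong to $\I$, because $f^{-1}(\alpha)\subseteq\bigcup_{\beta\le\alpha}2^\w\times P_\beta$. If $f^{-1}[S]\notin\I$, then $S$ is uncountable, so $S=S_x$ for some $x$. Then $f^{-1}[S]$ contains the $\I$-positive compact set $\{x\}\times2^\w$. Thus every $\I$-positive union of fibers contains an $\I$-positive Borel set.
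\end{example}

For general ccc ideals, the hypothesis on quasi-measurable cardinals in \cite{RZ} cannot be dropped.

\begin{example}\label{ex:ccc}
Assume Martin's Axiom, and assume that some set $W\subseteq\IR$ with $|W|<\mathfrak c$ carries an $\w_1$-saturated $\sigma$-ideal $\N$ containing all singletons. This holds after forcing Martin's Axiom and $\mathfrak c>\kappa$ by a ccc forcing, where $\kappa$ is measurable in the ground model \cite{P}.

Let $\I$ be the $\sigma$-ideal on $\IR$ generated by the Borel sets $B$ with $B\cap W\in\N$. It has a Borel base, contains all singletons, and admits no uncountable disjoint family of positive Borel sets. The singletons of $W$ form a disjoint subfamily of $\I$ with union $W\notin\I$. By Martin's Axiom, every $C\subseteq W$ equals $B\cap W$ for some Borel set $B$ \cite{MS}. If $C\notin\I$, then $B\cap W\notin\I$ while $B\cap W\setminus C=\emptyset$. So no subset of $W$ is completely $\I$-non-measurable in $W$.
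\end{example}

\begin{remark}
The number of pieces in Theorem~\ref{t:classical} is the best possible in ZFC, provided that a measurable cardinal is consistent. By Shelah \cite{Sh619} and Komj\'ath \cite{Ko}, there can be a non-null (respectively, non-meager) set of reals with no partition into uncountably many non-null (respectively, non-meager) sets. The family of singletons of such a set admits no partition of the required kind into $\w_1$ pieces.

Families of singletons also show that the hypotheses of Theorem~\ref{t:main} are needed. Separability cannot be dropped if $\mathfrak c$ is real-valued measurable. Ulam-smallness cannot be dropped if there is a measurable cardinal.
\end{remark}

The family in Example~\ref{ex:ccc} does not cover the space, and our proofs use separability in an essential way. So the following two questions are not answered here.

\begin{problem}
Let $\I$ be a ccc $\sigma$-ideal with a Borel base on a Polish space $X$. Does ZFC prove that every point-finite cover of $X$ by members of $\I$ has a subfamily whose union is completely $\I$-non-measurable in $X$?
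\end{problem}

\begin{problem}
Does Corollary~\ref{c:interval} hold for every Radon probability measure?
\end{problem}

\begin{thebibliography}{99}

\bibitem{BRZ} T.~Banakh, R.~Ra\l owski, Sz.~\.Zeberski, \emph{The Set-Cover game and non-measurable unions}, arXiv:2011.11342.

\bibitem{BJ} T.~Bartoszy\'nski, H.~Judah, \emph{Set Theory: On the Structure of the Real Line}, A K Peters, 1995.

\bibitem{BCGRN} J.~Brzuchowski, J.~Cicho\'n, E.~Grzegorek, C.~Ryll-Nardzewski, \emph{On the existence of nonmeasurable unions}, Bull. Acad. Polon. Sci. S\'er. Sci. Math. \textbf{27} (1979), 447--448.

\bibitem{CMRRZ} J.~Cicho\'n, M.~Morayne, R.~Ra\l owski, C.~Ryll-Nardzewski, Sz.~\.Zeberski, \emph{On nonmeasurable unions}, Topology Appl. \textbf{154} (2007), 884--893.

\bibitem{F} D.H.~Fremlin, \emph{Measure Theory}, Vol.~5, Torres Fremlin, 2008.

\bibitem{FT} D.H.~Fremlin, S.~Todor\v cevi\'c, \emph{Partitions of $[0,1]$ into negligible sets}, unpublished note, 2004.

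\bibitem{GS1} M.~Gitik, S.~Shelah, \emph{Forcings with ideals and simple forcing notions}, Israel J. Math. \textbf{68} (1989), 129--160.

\bibitem{GS2} M.~Gitik, S.~Shelah, \emph{More on real-valued measurable cardinals and forcing with ideals}, Israel J. Math. \textbf{124} (2001), 221--242.

\bibitem{H} F.~Hausdorff, \emph{Summen von $\aleph_1$ Mengen}, Fund. Math. \textbf{26} (1936), 241--255.

\bibitem{Ko} P.~Komj\'ath, \emph{On second-category sets}, Proc. Amer. Math. Soc. \textbf{107} (1989), 653--654.

\bibitem{KS} A.~Kumar, S.~Shelah, \emph{A transversal of full outer measure}, Adv. Math. \textbf{321} (2017), 475--485.

\bibitem{MS} D.A.~Martin, R.M.~Solovay, \emph{Internal Cohen extensions}, Ann. Math. Logic \textbf{2} (1970), 143--178.

\bibitem{P} K.~Prikry, \emph{Changing measurable into accessible cardinals}, Dissertationes Math. \textbf{68} (1970).

\bibitem{RZ} R.~Ra\l owski, Sz.~\.Zeberski, \emph{Completely nonmeasurable unions}, arXiv:1003.0918.

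\bibitem{RZ2} R.~Ra\l owski, Sz.~\.Zeberski, \emph{Complete nonmeasurability in regular families}, arXiv:1009.1022.

\bibitem{Sh619} S.~Shelah, \emph{The null ideal restricted to some non-null set may be $\aleph_1$-saturated}, Fund. Math. \textbf{179} (2003), 97--129.

\bibitem{Sh630} S.~Shelah, \emph{Properness without elementaricity}, J. Appl. Anal. \textbf{10} (2004), 169--289.

\bibitem{So} R.M.~Solovay, \emph{Real-valued measurable cardinals}, in: Axiomatic Set Theory, Proc. Sympos. Pure Math. \textbf{13}, Part I, Amer. Math. Soc., 1971, 397--428.

\bibitem{Z} Sz.~\.Zeberski, \emph{On completely nonmeasurable unions}, Math. Log. Quart. \textbf{53} (2007), 38--42.

\end{thebibliography}

\end{document}
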